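\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\FF}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\bN}{\boldsymbol N}
\newcommand{\bmu}{\boldsymbol\mu}
\newcommand{\brho}{\boldsymbol\rho}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\title{Surface Bounds and a Sharp H\"older Threshold for the
Thermodynamic Limit of Charged Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

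\begin{document}
\maketitle

\begin{abstract}
Electrons and nuclei are confined to a bounded open set, at zero or
positive temperature. For Dirichlet conditions we show that the grand
potential differs from its bulk value by at most a constant times the
volume of the boundary layer of unit width, whatever the set. The same
bound holds for Neumann conditions if the set satisfies the Sobolev
inequality, and its order is attained. For a Lipschitz domain dilated by
$L$ the error is therefore $O(L^2)$. For rougher walls we find the exact
threshold: the Neumann and Dirichlet limits agree for all domains of
H\"older class $C^{0,\alpha}$ if and only if $\alpha>4/5$.
\end{abstract}

\section{Introduction}

This paper is about the influence of the container on a large quantum
system of electrons and nuclei with Coulomb interaction. Lieb and
Lebowitz \cite{LL} proved that the thermodynamic limit exists when the
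wave functions vanish at the wall. Hainzl, Lewin and Solovej \cite{HLS}
gave a more general proof, based on the inequality of Graf and Schenker
\cite{GS}. Both results restrict the shape of the domains beyond asking
that the boundary layer have a small relative volume. Hasler and Solovej
\cite{HS} showed that Neumann, periodic and elastic conditions lead to
the same limit, for the dilates of a domain whose boundary is smooth
apart from isolated edges and corners. They also found a sequence of
domains, not obtained by dilation, for which the Neumann energy per
volume diverges.

These theorems assert convergence. They do not say how large the effect
of the wall is, or how rough a Neumann wall may be. We answer both
questions for the grand canonical ensemble.

First, the effect is at most of surface order. For Dirichlet conditions
this holds for every bounded open set, and for Neumann conditions the
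only property of the set which enters is its Sobolev constant. To our
knowledge the bound is new even for a cube with Dirichlet conditions.
The closest results are classical: the surface estimate of Alberti,
Choksi and Otto \cite{ACO} for a variational problem, and that of
Armstrong and Serfaty \cite{AS}, up to a logarithm, for the one component
plasma in a cube.

Second, for domains of class $C^{0,\alpha}$ with $4/5\le\alpha<1$ we
determine the exact power of the worst Neumann error. It reaches the
order of the volume at $\alpha=4/5$. Without interaction the critical
exponent is different: by the work of Netrusov and Safarov \cite{NS},
Weyl's law for the Neumann Laplacian holds for $\alpha>2/3$ (see
\cite{Di} for Schr\"odinger operators). The reason is that electrons in
different thin spikes of the wall do not feel the Pauli principle. They
can then gain energy as charged bosons do in the $N^{7/5}$ law of Dyson
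\cite{Dy} and Conlon, Lieb and Yau \cite{CLY}.

Our main tool is a quantum screening lemma. As in the classical theory
\cite{ACO,AS}, we cut off the electric field and put compensating charges
along the cut; a compensating layer also appears in \cite{LLS}. The
charges needed depend on the positions of all the particles. We therefore
measure them, with finite resolution, and insert particles according to
the outcome. This costs a kinetic energy of surface order and no entropy.
We combine the lemma with strong subadditivity, whose use for Coulomb
systems goes back to \cite{HLS}. Averaging over the position of the cut
then reduces the problem to stability estimates in cubes of fixed size.

Section \ref{sec:model} contains the definitions and the results, and
Section \ref{sec:proofs} the proofs.

\section{Model and Statement of Results}\label{sec:model}

The electrons are fermions with two spin states, and the nuclei are
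spinless bosons. Particle $i$ has mass, charge and chemical potential
$(M_i,q_i,\mu_i)=(1,-1,\mu_e)$ if it is an electron and $(M,z,\mu_n)$ if
it is a nucleus, where $M,z>0$. On the Fock space over a bounded open set
$\Lambda\subset\R^3$ the Hamiltonian is
\[
H^B_\Lambda=T+V,\qquad T=-\sum_iM_i^{-1}\Delta_i,\qquad
V=\sum_{i<j}\frac{q_iq_j}{|x_i-x_j|}.
\]
The Laplacian has form domain $H^1_0(\Lambda)$ for $B=\mathrm D$ and
$H^1(\Lambda)$ for $B=\mathrm N$. We write $\bN=(N_e,N_n)$ for the
particle numbers, $N=N_e+N_n$, and $\bmu=(\mu_e,\mu_n)$. The grand
potential is
\[
G^B(\Lambda)=-\beta^{-1}\log\Tr e^{-\beta(H^B_\Lambda-\bmu\cdot\bN)},
\]
so that $-G^B(\Lambda)/|\Lambda|$ is the pressure. For $\beta=\infty$ it
is defined as the bottom of the spectrum of $H^B_\Lambda-\bmu\cdot\bN$.
Throughout, $0<\beta\le\infty$ and $\bmu\in\R^2$ are arbitrary, and
$\Lambda_L=L\Lambda$.

\begin{definition}
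For a bounded open set $\Lambda$ we put
\[
\Sigma(\Lambda)=|\{x\in\Lambda:\dist(x,\partial\Lambda)<1\}|.
\]
We say that $\Lambda$ has Sobolev constant $C_S$ if
$\|\phi\|_6^2\le C_S(\|\nabla\phi\|_2^2+\|\phi\|_2^2)$ for all
$\phi\in H^1(\Lambda)$. It is of class $C^{0,\alpha}$ if near each
boundary point it coincides, after a rotation, with the region below the
graph of an $\alpha$-H\"older function on $\R^2$.
\end{definition}

\begin{theorem}\label{thm:main}
There is a number $g=g(\beta,\bmu)\le0$ such that
\begin{itemize}
\item[(a)] $\big|G^{\rm D}(\Lambda)-g|\Lambda|\big|\le C\,\Sigma(\Lambda)$
for every bounded open set $\Lambda$;
\item[(b)] $\big|G^{\rm N}(\Lambda)-g|\Lambda|\big|\le C\,\Sigma(\Lambda)$
for every bounded open set $\Lambda$ with Sobolev constant $C_S$.
\end{itemize}
The constant $C$ depends only on $z$, $M$, upper bounds for $|\bmu|$ and
$\beta^{-1}$, and in (b) on $C_S$.
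\end{theorem}

Of course $g$ is the limit found in \cite{LL}, but the proof does not use
that result. If $\Lambda$ has a Lipschitz boundary, as do the domains of
\cite{HS}, then the sets $\Lambda_L$, $L\ge1$, have a common Sobolev
constant, and we obtain
\[
G^{\rm D}(\Lambda_L)=g|\Lambda|L^3+O(L^2),\qquad
G^{\rm N}(\Lambda_L)=g|\Lambda|L^3+O(L^2).
\]
Below Lipschitz regularity the second formula fails.

\begin{theorem}\label{thm:holder}
Let $4/5\le\alpha<1$ and $\gamma=(14-4\alpha)/(7\alpha-2)$.
\begin{itemize}
\item[(a)] If $\Lambda$ is of class $C^{0,\alpha}$, then
$\big|G^{\rm N}(\Lambda_L)-g|\Lambda_L|\big|\le CL^\gamma(\log L)^C$ for
large $L$.
\item[(b)] There are a connected set $\Lambda$ of class $C^{0,\alpha}$, a
constant $c>0$ and a sequence $L\to\infty$ along which
$G^{\rm N}(\Lambda_L)\le g|\Lambda_L|-cL^\gamma$.
\end{itemize}
Since $\gamma=3$ for $\alpha=4/5$ and $\gamma<3$ for $\alpha>4/5$, the
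convergence $G^{\rm N}(\Lambda_L)/|\Lambda_L|\to g$ holds for all sets of
a class $C^{0,\alpha}$, $0<\alpha\le1$, if and only if $\alpha>4/5$.
\end{theorem}

Let $f^B(\bN,\Lambda)$ be the canonical free energy per unit volume, or
the ground state energy per unit volume if $\beta=\infty$. Assume for the
moment that $z$ is rational. We recall from \cite{LL}, see also
\cite[Sec.~2]{HS}, that along growing balls and for neutral particle
numbers ($N_e=zN_n$) with limiting density $\brho$, the Dirichlet
quantity converges to a convex function $f(\brho)$, and that
$g=\inf_{\brho}(f(\brho)-\bmu\cdot\brho)$, the infimum being over neutral
densities.

\begin{corollary}\label{cor}
Let $\Sigma(\Lambda_l)/|\Lambda_l|\to0$, and let $\bN_l$ be neutral with
$\bN_l/|\Lambda_l|\to\brho\ne0$. Then
$f^{\rm D}(\bN_l,\Lambda_l)\to f(\brho)$. Also
$f^{\rm N}(\bN_l,\Lambda_l)\to f(\brho)$ if the $\Lambda_l$ have a common
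Sobolev constant, or if they are dilates of a set of class $C^{0,\alpha}$
with $\alpha>4/5$.
\end{corollary}

\begin{example}\label{ex}
The order of the error in Theorem \ref{thm:main}\,(b) cannot be improved.
Give one face of a cube of side $L$ a smooth periodic corrugation which
does not depend on $L$. These sets have a common Sobolev constant, and
$\Sigma=O(L^2)$. Lemma \ref{lem:comb} below, with a small fixed $h$,
provides a corrugation for which $G^{\rm N}\le g|\Lambda|-L^2$ and
$G^{\rm N}\le G^{\rm D}-L^2$.
\end{example}

\begin{remark}
For the dilates of a fixed smooth domain we do not prove that the term of
order $L^2$ has a limiting coefficient, or that it is nonzero. We also
claim no rate in Corollary \ref{cor}.
\end{remark}

The Neumann statements in Theorem \ref{thm:main}, Theorem
\ref{thm:holder}\,(a) and Corollary \ref{cor} extend by monotonicity to
every Laplacian between the Neumann and the Dirichlet one, for instance
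the periodic Laplacian on a box. Elastic conditions, denoted by
$B=\sigma$, are given by the form
$\int_\Lambda|\nabla\phi|^2+\sigma\int_{\partial\Lambda}|\phi|^2$ on
$H^1(\Lambda)$. For $\sigma<0$ they are not of this type.

\begin{theorem}\label{thm:elastic}
If $\Lambda$ has a Lipschitz boundary and $\sigma\in\R$, then
$G^\sigma(\Lambda_L)=g|\Lambda|L^3+O(L^2)$.
\end{theorem}

\section{Proofs}\label{sec:proofs}

We begin with the corollary. Theorem \ref{thm:main} is proved in
Subsection \ref{sub:main}, assuming a screening lemma and a stability
lemma which are proved in Subsections \ref{sub:screen} and
\ref{sub:stab}. The remaining subsections treat H\"older domains and
elastic conditions. The positive constants $c,C$ may change from line to
line.

We shall use that for $R\ge1$
\begin{equation}\label{eq:layer}
|\{x\in\Lambda:\dist(x,\partial\Lambda)<R\}|\le CR^3\,\Sigma(\Lambda).
\end{equation}
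Indeed, if $1\le\dist(x,\partial\Lambda)<R$, then the ball $B(x,R)$
contains a ball of radius $1/2$ lying in the unit layer, centered on the
segment from $x$ to a nearest boundary point. Integrate this over $x$.

\subsection{Proof of Corollary \ref{cor}}

By convexity we can choose $\bmu$ with $f(\brho)=g+\bmu\cdot\brho$. Since
$|\Lambda_l|f^B(\bN_l,\Lambda_l)\ge G^B(\Lambda_l)+\bmu\cdot\bN_l$,
Theorems \ref{thm:main} and \ref{thm:holder} give
$\liminf f^B\ge f(\brho)$.

The upper bound is needed only for $B=\mathrm D$, and is obtained as in
\cite{LL}. Fix finitely many disjoint balls filling a fraction $1-\delta$
of the unit cube. Put a scaled copy of this family into each cube of the
grid $R\Z^3$ which lies in $\Lambda_l$. By \eqref{eq:layer} these cubes
have total volume $(1-o(1))|\Lambda_l|$. Distribute the particles among
the balls in neutral groups, in proportion to the volumes up to bounded
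rounding errors. The equilibrium states of the balls can be taken
rotation invariant, and then their mean interaction vanishes by Newton's
theorem. Letting $l\to\infty$ and then $R\to\infty$ we find
$\limsup f^{\rm D}\le(1-\delta)f(\brho/(1-\delta))$. Now let
$\delta\to0$. \qed

\subsection{Proof of Theorem \ref{thm:main}}\label{sub:main}

By a \emph{state} we mean a density matrix $\Gamma$ which commutes with
$\bN$ and has bounded particle number and finite kinetic energy. We write
$\av{\cdot}$ for its expectation and $S(\Gamma)$ for its entropy. By the
variational principle,
\[
G^B(\Lambda)=\inf_\Gamma\FF(\Gamma),\qquad
\FF(\Gamma)=\av{T+V-\bmu\cdot\bN}-\beta^{-1}S(\Gamma).
\]
For the domains in our theorems all terms are finite, by the one particle
estimates \eqref{eq:LT} and Lemma \ref{lem:excl} below.

We use localization in Fock space, see the appendix of Part II of
\cite{HLS}. For a Lipschitz function $0\le\chi\le1$, the state
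$\Gamma_\chi$ is obtained by lifting the isometry
$\phi\mapsto\chi\phi\oplus(1-\chi^2)^{1/2}\phi$ to Fock space and tracing
out the second factor. Its reduced density matrices are those of $\Gamma$
multiplied on both sides by $\chi\otimes\dots\otimes\chi$. Thus its
position distribution arises by keeping each particle independently with
probability $\chi(x_i)^2$.

Fix $\xi\in C_0^\infty((-3/4,3/4)^3)$, the square of a real smooth
function, such that the translates $\xi_a=\xi(\cdot-a)$ satisfy
$\sum_{a\in\Z^3}\xi_a^2=1$. For $A\subset\Z^3$ put
\[
\theta_A=\sum_{a\in A}\xi_a^2,\qquad
S_\Gamma(A)=S(\Gamma_{\sqrt{\theta_A}}).
\]
Strong subadditivity \cite{LR}, in the form given in \cite{HLS}, says that
$S_\Gamma(A\cup A')+S_\Gamma(A\cap A')\le S_\Gamma(A)+S_\Gamma(A')$. For
finite $A$ it implies
\begin{equation}\label{eq:ent}
S(\Gamma)\le S_\Gamma(A)+\sum_{a\notin A}S_\Gamma(\{a\}),\qquad
\#A\cdot S(\Gamma)\le\sum_{v\in\Z^3}S_\Gamma(A+v).
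\end{equation}
The second inequality is Shearer's. To see it, enumerate the finitely
many sites $a_1,a_2,\dots$ for which $\xi_a$ does not vanish on
$\Lambda$, and let
$t_j=S_\Gamma(\{a_1,\dots,a_j\})-S_\Gamma(\{a_1,\dots,a_{j-1}\})$. Then
$S_\Gamma(A')\ge\sum_{a_j\in A'}t_j$ for all $A'$, and each site lies in
exactly $\#A$ translates of $A$.

Next we split the Coulomb energy. Let $Y=(1-\Delta)^{-1}$ and
$\widetilde Y=(-\Delta)^{-1}-Y=(-\Delta+\Delta^2)^{-1}$ on $\R^3$. By the
Schwarz inequality in Fourier space,
\begin{equation}\label{eq:thomson}
(\dv J+v,\,Y(\dv J+v)),\quad
(\dv J-\Delta v,\,\widetilde Y(\dv J-\Delta v))
\ \le\ \|J\|_2^2+\|v\|_2^2 .
\end{equation}
To a configuration of particles we associate
\[
\nu=\sum_iq_i\delta_{x_i},\quad u=Y\nu,\quad
E=-\nabla\widetilde Y\nu,\quad e=2\pi(u^2+|E|^2).
\]
Then $\dv E=u$ and $\int e=2\pi(\nu,\widetilde Y\nu)<\infty$. For a
weight $w$ put $N[w]=\sum_iw(x_i)$,
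$T[w]=-\sum_iM_i^{-1}\nabla_i\cdot w(x_i)\nabla_i$ (as a form), and
\begin{gather*}
V_Y[w]=\sum_{i<j}q_iq_j\,\frac{w(x_i)+w(x_j)}2\,
\frac{\exp(-|x_i-x_j|)}{|x_i-x_j|},\\
H_1[w]=T[w]-\sum_i(\mu_i+\tfrac12q_i^2)\,w(x_i),\qquad
H_2[w]=V_Y[w]+\int we .
\end{gather*}
These are linear in $w$, and $T+V-\bmu\cdot\bN=H_1[1]+H_2[1]$. We write
$V_Y=V_Y[1]$ for the Yukawa energy, and $V_Y^\lambda$ for the Yukawa
energy of the charges $q_i\lambda(x_i)$.

\begin{lemma}\label{lem:ims}
Let $\lambda\in C_0^\infty(\R^3)$ be real and
$r_\lambda=2\dv(u\nabla\lambda)-u\Delta\lambda$. Then
\[
\lambda\nu=(1-\Delta)(\lambda u)+r_\lambda,\qquad
V_Y^\lambda\le V_Y[\lambda^2]+2\pi(r_\lambda,Yr_\lambda).
\]
\end{lemma}

\begin{proof}
The identity is the product rule. For smooth $\nu$, integration by parts
gives
$\|\lambda u\|_{H^1}^2=(\lambda^2\nu,u)+\int|\nabla\lambda|^2u^2$ and
$(\lambda u,r_\lambda)=-\int|\nabla\lambda|^2u^2$. Hence
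$(\lambda\nu,Y\lambda\nu)-(\lambda^2\nu,Y\nu)\le(r_\lambda,Yr_\lambda)$.
The left side has the kernel $-\frac12(\lambda(x)-\lambda(y))^2Y(x-y)$,
which is continuous and vanishes on the diagonal. The right side is
continuous in $u\in L^2$. So the inequality passes to point charges.
\end{proof}

For finite $A\subset\Z^3$ let $\partial A$ be the set of sites at
$\ell^\infty$-distance exactly $1$ from $A$. Put $Q_b=b+(-1,1)^3$,
$A^+=A+(-2,2)^3$ and $\kappa(x)=(1+|x|)^{-6}$. For a state $\Gamma$ on
any bounded open set containing $A^+$ we define
\begin{align*}
R(\Gamma,A)&=\sum_{b\in\partial A}\Big\langle
1+\int_{Q_b}e+N[\kappa(\cdot-b)]\Big\rangle,\\
\Phi(\Gamma,A)&=\av{H_1[\theta_A]+H_2[\theta_A^2]}
-\beta^{-1}S_\Gamma(A)+C_0R(\Gamma,A).
\end{align*}
Let $\Phi(A)$ be the infimum of $\Phi(\Gamma,A)$ over all such sets and
states. The constant $C_0$ is fixed by the following lemma.

\begin{lemma}[Screening]\label{lem:screen}
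There is a constant $C_0$ such that
$G^{\rm D}(\Lambda)\le\sum_p\Phi(A_p)$ whenever $A_1^+,\dots,A_n^+$ are
disjoint subsets of $\Lambda$.
\end{lemma}

Given $\Lambda$ with its boundary condition, a cube $Q$ and $K\ge1$, let
$D_K(Q)\in[0,\infty]$ be the smallest number such that all states with
all particles in $Q$ satisfy
\begin{equation}\label{eq:D}
\av{V_Y}\ge\av{KN-K^{-1}T}-D_K(Q),\qquad
S(\Gamma)\le\av{N+K^{-1}T}+D_K(Q).
\end{equation}

\begin{lemma}[Stability]\label{lem:stab}
In both cases of Theorem \ref{thm:main}, a cube $Q$ of side $l\ge1$
satisfies $D_K(Q)\le C_K|Q|$ and $D_K(Q)\le C_{K,l}|Q\cap\Lambda|$.
\end{lemma}

Taking $K$ large, we see that Dirichlet states in a cube $Q$ of side at
least $1$ obey
\begin{equation}\label{eq:apriori}
\FF(\Gamma)\ge\Big\langle\tfrac12T+N+\int e\Big\rangle-C|Q|.
\end{equation}
Therefore $g:=\liminf_{|Q|\to\infty}G^{\rm D}(Q)/|Q|$, taken over cubes,
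satisfies $-C\le g\le0$.

\begin{lemma}\label{lem:phi}
For every finite $A\subset\Z^3$ we have
$|\Phi(A)-g\,\#A|\le C\,\#\partial A$.
\end{lemma}

\begin{proof}
Let $A\neq\emptyset$, and let $\Gamma$ be a Dirichlet state in a large
cube $Q$ with $\FF(\Gamma)\le G^{\rm D}(Q)+1\le1$. By \eqref{eq:apriori}
and \eqref{eq:D}, $\av{T+N+\int e}\le C|Q|$ and $\av{H_2[1]}\ge-C|Q|$.
Extend $\Gamma$ by zero and let $\Gamma^y$ be its translate by
$y\in\R^3$. Integrate $\Phi(A)\le\Phi(\Gamma^y,A)$ over the set
$\mathcal Y$ of those $y$ for which $Q+y$ meets $A^+$. Off $\mathcal Y$
all terms in $\Phi(\Gamma^y,A)$ are nonnegative, so we may integrate each
of them over $\R^3$, except for the constant term in $R$. By
\eqref{eq:ent}, $\int S_{\Gamma^y}(A)\,dy\ge\#A\cdot S(\Gamma)$. Moreover
$\int\theta_A=\#A$ and $0\le\#A-\int\theta_A^2\le C\#\partial A$. Thus
\[
|\mathcal Y|\,\Phi(A)\le\#A\cdot\FF(\Gamma)+C\,\#\partial A\,|\mathcal Y|.
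\]
As $|\mathcal Y|/|Q|\to1$, the upper bound on $\Phi(A)$ follows.

For the lower bound fix an integer $l$ much larger than the diameter of
$A^+$. In a cube $Q$ of side $nl$ place $n^3$ translates of $A^+$ by
vectors in $l\Z^3$. Let $A'$ consist of the sites $a$ for which $\{a\}^+$
lies in $Q$ and meets none of these translates. Then
\[
\#\partial A'+\big|\,|Q|-n^3\#A-\#A'\,\big|
\le C(n^3\#\partial A+n^2l^2).
\]
By Lemma \ref{lem:screen} and the upper bound for $A'$,
\[
G^{\rm D}(Q)\le n^3\Phi(A)+g(|Q|-n^3\#A)+C(n^3\#\partial A+n^2l^2).
\]
Divide by $n^3$ and let $n\to\infty$.
\end{proof}

Given $\Lambda$, let $Z=\{a\in\Z^3:a+[-3,3]^3\subset\Lambda\}$. By
\eqref{eq:layer}, $\#\partial Z\le C\Sigma(\Lambda)$ and
$0\le|\Lambda|-\#Z\le C\Sigma(\Lambda)$. Lemmas \ref{lem:screen} and
\ref{lem:phi} therefore give
\begin{equation}\label{eq:upper}
G^{\rm N}(\Lambda)\le G^{\rm D}(\Lambda)\le G^{\rm D}(Z^+)
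\le g|\Lambda|+C\Sigma(\Lambda).
\end{equation}
For the opposite bound we introduce, with a small $\epsilon>0$,
\[
W(x)=\min\Big\{1,\sum_{b\in\Z^3\setminus Z}\kappa(\epsilon(x-b))\Big\},
\qquad P_j=\epsilon^{-1}Q_j,\qquad W_j=W(j/\epsilon)\quad(j\in\Z^3).
\]
Then $|\nabla W|\le6\epsilon W$, so $W$ is comparable to $W_j$ on $P_j$.
Also $W=1$ on $\Z^3\setminus Z$, and
\begin{equation}\label{eq:W}
\int_\Lambda W+\sum_{b\in Z\cup\partial Z}W(b)\le C_\epsilon\Sigma(\Lambda),
\qquad \sum_{b\in\Z^3}W(b)\kappa(x-b)\le C_\epsilon W(x).
\end{equation}
The first bound follows from \eqref{eq:layer} and
$\#\{a\in Z:a+v\notin Z\}\le|v|\,\#\partial Z$, which is seen by
following a fixed lattice path from $a$ to $a+v$ until it leaves $Z$. The
second follows from $\sum_b\kappa(x-b)\kappa(b-y)\le C\kappa(x-y)$.

\begin{lemma}\label{lem:lower}
There are constants $\epsilon,K_0,C>0$, independent of $\Lambda$, such
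that for $K\ge K_0$ every state on $\Lambda$ satisfies
\[
\FF(\Gamma)\ge g|\Lambda|+\tfrac14\av{T[W]+KN[W]}
-C\Sigma(\Lambda)-C\sum_jW_jD_K(P_j).
\]
\end{lemma}

\begin{proof}
For $0<t<1$ let $A_t=\{a\in\Z^3:W(a)<t\}\subset Z$, and let a bar denote
the average over $t$. Put
\begin{align*}
w_1&=\overline{1-\theta_{A_t}}=\sum_aW(a)\xi_a^2,\\
w_2&=\overline{1-\theta_{A_t}^2}
=\sum_{a,b}\max\{W(a),W(b)\}\,\xi_a^2\xi_b^2 .
\end{align*}
For small $\epsilon$ both lie between $W/2$ and $2W$, and
$|\nabla w_2|+|\nabla^2w_2|\le C\epsilon W$. A site $b$ belongs to
$\partial A_t$ for a set of $t$ of measure at most $C\epsilon W(b)$, and
only if $b\in Z\cup\partial Z$. By \eqref{eq:W}, Lemma \ref{lem:phi} and
$g\le0$,
\begin{align*}
\overline{R(\Gamma,A_t)}&\le C\epsilon\Big\langle\int We\Big\rangle
+C_\epsilon\big(\av{N[W]}+\Sigma(\Lambda)\big),\\
\overline{\Phi(\Gamma,A_t)}&\ge g|\Lambda|-C_\epsilon\Sigma(\Lambda).
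\end{align*}
The first inequality in \eqref{eq:ent} gives
\begin{multline}\label{eq:diff}
\FF(\Gamma)-\overline{\Phi(\Gamma,A_t)}\ge
\Big\langle H_1[w_1]+V_Y[w_2]+\int w_2e\Big\rangle\\
-\beta^{-1}\sum_aW(a)S_\Gamma(\{a\})-C_0\overline{R(\Gamma,A_t)}.
\end{multline}
Let $\lambda_j(x)=w_2(x)^{1/2}\xi(\epsilon x-j)$. Then
$\sum_j\lambda_j^2=w_2$ and
$|\nabla\lambda_j|+|\Delta\lambda_j|\le C\epsilon W^{1/2}1_{P_j}$. By
Lemma \ref{lem:ims} and \eqref{eq:thomson},
\[
V_Y[w_2]\ge\sum_jV_Y^{\lambda_j}-C\epsilon^2\int We .
\]
We now fix $\epsilon$ so small that $\int w_2e$ absorbs both error terms
containing $e$.

Let $c_j=\sup_{P_j}w_2$ and $\chi_j=(\lambda_j^2/c_j)^{1/4}\le1$. These
functions are uniformly Lipschitz, and $\av{V_Y^{\lambda_j}}$ equals
$c_j$ times the expectation of $V_Y$ in $\Gamma_{\chi_j}$. Since
$\sum_jc_j\chi_j^2\ge w_2$, summing \eqref{eq:D} gives
\[
\sum_j\av{V_Y^{\lambda_j}}\ge K\av{N[w_2]}-CK^{-1}\av{T[W]+N[W]}
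-C\sum_jW_jD_K(P_j).
\]
Each $\xi_a$ is supported in some $P_j$, so in the same way
\[
\sum_aW(a)S_\Gamma(\{a\})\le C\av{N[W]+K^{-1}T[W]}+C\sum_jW_jD_K(P_j).
\]
Insert these bounds into \eqref{eq:diff} and take $K$ large.
\end{proof}

\noindent\emph{Proof of Theorem \ref{thm:main}.} The upper bounds are
\eqref{eq:upper}. By Lemma \ref{lem:stab} and \eqref{eq:W},
$\sum_jW_jD_K(P_j)\le C_K\int_\Lambda W\le C_K\Sigma(\Lambda)$. So Lemma
\ref{lem:lower} gives the lower bounds. \qed

\subsection{Proof of Lemma \ref{lem:screen}}\label{sub:screen}

We first treat one pair $(\Gamma,A)$ and construct a Dirichlet state
$\Gamma'$ in $A^+$ with $\FF(\Gamma')\le\Phi(\Gamma,A)$. Write
$\theta=\theta_A$, $\chi=\sqrt\theta$ and $R=R(\Gamma,A)$. We have
$|\nabla\chi|^2\le\sum_a|\nabla\xi_a|^2\le C$. Outside
$\cT=\bigcup_{b\in\partial A}Q_b$ the function $\theta$ is locally equal
to $0$ or to $1$. Partition $\cT$ into measurable sets
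$\cT_b\subset Q_b$, $b\in\partial A$, and put
\[
s=\nabla\theta\cdot E+u\Delta\theta,\qquad s_b=\int_{\cT_b}s .
\]
By Lemma \ref{lem:ims} and $\dv E=u$,
\begin{equation}\label{eq:cut}
\theta\nu+s=\dv(\theta E+2u\nabla\theta)-\Delta(\theta u).
\end{equation}
So $s$ is the charge which would confine the field to $A^+$. As a
function of the configuration, $s_b$ has the form
$\sum_iq_i\varphi_b(x_i)$ with $\varphi_b$ bounded, and
\begin{equation}\label{eq:sb}
s_b^2\le C\int_{Q_b}e,\qquad|\nabla\varphi_b(x)|^2\le C\kappa(x-b).
\end{equation}
The last bound holds because the gradient of the kernel of $Y$ and the
Hessian of the kernel of $\widetilde Y$ are locally integrable and
$O(|x|^{-3})$ at infinity.

For $b\in\partial A$ the cube $b+(-1/8,1/8)^3$ has positive distance from
the support of $\theta$. For $y\in\R$ choose a state $\pi_b(y)$ in this
cube with mean total charge $y$, such that its kinetic energy, Coulomb
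energy, particle number, and the squared $L^2$-norm of its mean charge
density are at most $C(1+y^2)$. To do so, put $n$ particles of one
species into different subcubes of side about $n^{-1/3}$, each in a
rescaled bump function, and mix two consecutive values of $n$. Let
$\zeta\in C_0^\infty(-1,1)$ be real and even with $\int\zeta^2=1$. For
$y\in\R^{\partial A}$ let $\zeta_y$ be multiplication by
$\prod_b\zeta(y_b-s_b)$. The trial state is
\[
\Gamma'=\int dy\;(\zeta_y\Gamma\zeta_y)_\chi\otimes
\bigotimes_{b\in\partial A}\pi_b(y_b).
\]

\emph{Entropy.} By Plancherel's theorem, $\int\zeta_y\Gamma\zeta_y\,dy$
is an average of conjugates of $\Gamma$ by the unitaries
$\exp(i\sum_bk_bs_b)$, $k\in\R^{\partial A}$. These are lifts of one
particle multiplication operators, so they commute with localization. By
concavity, the first marginal of $\Gamma'$ has entropy at least
$S(\Gamma_\chi)$. Conditional entropy is concave \cite{LR} and
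nonnegative on product states. Hence
$S(\Gamma')\ge S(\Gamma_\chi)=S_\Gamma(A)$.

\emph{Kinetic energy.} Since $\int\zeta\zeta'=0$, every wave function
$\Psi$ satisfies
\[
\int dy\,\|\nabla_i(\chi(x_i)\zeta_y\Psi)\|^2
=\|\nabla_i(\chi(x_i)\Psi)\|^2
+q_i^2\|\zeta'\|_2^2\sum_b\|(\chi\nabla\varphi_b)(x_i)\Psi\|^2 .
\]
The first term on the right equals
$\int\theta(x_i)|\nabla_i\Psi|^2
+\int(|\nabla\chi|^2-\frac12\Delta\theta)(x_i)|\Psi|^2$. By
\eqref{eq:sb}, the expectation of $T-\bmu\cdot\bN$ in $\Gamma'$,
including the inserted particles, is at most
$\av{T[\theta]-\sum_i\mu_i\theta(x_i)}+CR$.

\emph{Coulomb energy.} The positions in $\Gamma'$ can be sampled as
follows. Draw a configuration from $\Gamma$. Then, independently, keep
particle $i$ with probability $\theta(x_i)$, and for each $b$ draw $y_b$
with density $\zeta(y_b-s_b)^2$ and particles from $\pi_b(y_b)$. We
condition on the original configuration. Let $\sigma_b$ be the mean
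charge density inserted at $b$. Then $\int\sigma_b=s_b$ and
$\|\sigma_b\|_2^2\le C(1+s_b^2)$. Put $\sigma=\sum_b\sigma_b$ and
$\nu'=\theta\nu+\sigma$. By independence, the conditional mean of the
Coulomb energy is at most
\[
V_Y^\theta+4\pi(\theta\nu,Y\sigma)+2\pi(\sigma,Y\sigma)
+2\pi(\nu',\widetilde Y\nu')-\tfrac12\sum_iq_i^2\theta(x_i)^2
+C\sum_b(1+s_b^2).
\]
Since $\theta\sigma=0$, we have $(\theta\nu,Y\sigma)=(r_\theta,Y\sigma)$.
By Lemma \ref{lem:ims} and \eqref{eq:thomson} the first three terms are
at most
\begin{equation}\label{eq:short}
V_Y[\theta^2]+2\pi(r_\theta+\sigma,Y(r_\theta+\sigma))
\le V_Y[\theta^2]+C\int_\cT e+C\,\#\partial A .
\end{equation}
The function $\sigma_b-s1_{\cT_b}$ has mean zero on $Q_b$. Solving a
Neumann problem on $Q_b$, we write it as $\dv J_b$ on $\R^3$, where $J_b$
vanishes outside $Q_b$ and $\|J_b\|_2\le C\|\sigma_b-s1_{\cT_b}\|_2$. By
\eqref{eq:cut},
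$\nu'=\dv(\theta E+2u\nabla\theta+\sum_bJ_b)-\Delta(\theta u)$. So
\eqref{eq:thomson} gives
\begin{equation}\label{eq:long}
2\pi(\nu',\widetilde Y\nu')\le\int\theta^2e+C\int_\cT e+C\,\#\partial A .
\end{equation}
Finally $\theta-\theta^2\le1_\cT$. Altogether
$\FF(\Gamma')\le\Phi(\Gamma,A)$ if $C_0$ is large enough.

For several pairs $(\Gamma_p,A_p)$ we take the tensor product of the
states $\Gamma_p'$. Given the original configurations, the mean
interaction of two systems $p\ne p'$ is
$4\pi(\nu_p',(Y+\widetilde Y)\nu_{p'}')$. Because the supports are
disjoint, Lemma \ref{lem:ims} shows that
$(\nu_p',Y\nu_{p'}')=((r_\theta+\sigma)_p,Y(r_\theta+\sigma)_{p'})$. The
interactions are thus accounted for by replacing $r_\theta+\sigma$ and
$\nu'$ on the left of \eqref{eq:short} and \eqref{eq:long} by their sums
over $p$. The fields $J,v$ used in \eqref{eq:thomson} for different $p$
live in the disjoint sets $A_p^+$. Hence the right sides simply add. \qed

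\subsection{Proof of Lemma \ref{lem:stab}}\label{sub:stab}

We decompose the Yukawa potential into balls, following \cite{FL,HaSe}.
For a bounded function $b$ of compact support put
$\nu(b)=\sum_iq_ib(x_i)$ and
\[
v(b)=\nu(b)^2-\sum_iq_i^2b(x_i)^2,\qquad
\bar v(b)=\int v(b(\cdot-y))\,dy,\qquad V_r=r^{-4}\bar v(1_{B(0,r)}).
\]
Then
\begin{equation}\label{eq:balls}
V_Y=\frac1{2\pi}\int_0^\infty\exp(-2r)(1+2r+2r^2+r^3)\,V_r\,\frac{dr}r .
\end{equation}
This is checked by differentiating twice in the distance $t$ of a pair:
the overlap of two balls of radius $r$ has second derivative $\pi t/2$
for $t<2r$.

If a ball contains $n$ electrons and $k$ nuclei, then
\[
v=(n-zk)^2-n-z^2k\ge ck1_{k\ge2}-Cn1_{k\ge1}.
\]
This is clear if $nk=0$, and otherwise follows from
$(zk-n)^2\ge2z(zk-n)-z^2$. Hence
\begin{multline}\label{eq:Vr}
rV_r\ge c\,\#\{\text{nuclei within $r$ of another nucleus}\}\\
-C\,\#\{\text{electrons within $2r$ of a nucleus}\}.
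\end{multline}
Let $\delta_i$ be the minimum of $1$ and the distance from particle $i$
to the nearest other nucleus. Integrating, we obtain a Yukawa form of the
inequality of \cite{LY},
\[
V_Y\ge c\sum_{\rm nuclei}\delta_i^{-1}
-C\sum_{\rm electrons}\delta_i^{-1}-CN .
\]
From here we argue much as in \cite{HS}. By \cite{FLS}, a Sobolev
inequality for the Dirichlet or Neumann Laplacian implies, for $U\ge0$,
\begin{equation}\label{eq:LT}
\#\{\text{negative eigenvalues of }1-\Delta-U\}\le C\int_\Lambda U^{3/2},
\quad \Tr(1-\Delta-U)_-\le C\int_\Lambda U^{5/2},
\end{equation}
with $C$ depending only on the Sobolev constant. In the Dirichlet case
this constant is universal.

Let $m=|Q\cap\Lambda|$. For fixed nuclei,
$\int_{Q\cap\Lambda}\delta^{-5/2}\le m+CN_n$. Also
$\sum_{\rm nuclei}\delta_i^3\le C|Q|$. By \eqref{eq:LT} and H\"older's
inequality, with $T_n$ the kinetic energy of the nuclei,
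\[
K^{-1}T+V_Y-KN\ge K^{-1}T_n+c|Q|^{-1/3}N_n^{4/3}-C_K(m+N_n)\ge-C_K|Q| .
\]
The Sobolev inequality also gives $T_n\ge(cm^{-2/3}-C)N_n$. So if $m$ is
below a constant depending on $K$, the lower bound improves to $-C_Km$.
This proves both claims for the first inequality in \eqref{eq:D}.

For the second, $S(\Gamma)\le\av{N+K^{-1}T}+\log\Tr\exp(-N-K^{-1}T)$,
where the Laplacian is restricted to functions vanishing outside $Q$. By
\eqref{eq:LT} this Laplacian has at most $Cm(2+t)^{3/2}$ eigenvalues
below $t$. The logarithm is bounded by a multiple of the one particle
heat traces, hence by $C_Km$. \qed

\subsection{Proof of Theorem \ref{thm:holder}\,(a)}

The set of points within a fixed distance of $\partial\Lambda_L$ has
volume $O(L^{3-\alpha})$, and $3-\alpha<\gamma$. By \eqref{eq:upper} and
Lemma \ref{lem:lower} we have to estimate $\sum_jW_jD_K(P_j)$ for
$K=K_0$. Cubes whose closure misses $\partial\Lambda_L$ contribute
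$O(\Sigma(\Lambda_L))$, by the Dirichlet case of Lemma \ref{lem:stab}.

Let $P$ be one of the remaining $O(L^{3-\alpha})$ cubes. For large $L$ it
lies in one of finitely many charts. We may thus replace $\Lambda_L$ by
$\Omega=\{x_3<\varphi(x')\}$, where
$|\varphi(x')-\varphi(y')|\le\Theta|x'-y'|^\alpha$ and
$\Theta=CL^{1-\alpha}$. Let $d(x)=\varphi(x')-x_3$ be the depth, and put
\[
h_*=\Theta^{-2/(7\alpha-2)},\qquad
\omega=1+\Big(\frac\Theta{d+h_*}\Big)^{2/\alpha}\le2h_*^{-7},\qquad
I=1+\int_{P\cap\Omega}\omega^{10/7}.
\]
The sum of $I$ over the cubes is at most
$C(L^{3-\alpha}+L^2h_*^{-9})\le CL^\gamma$. With $\LL=\log L$, it is
therefore enough to prove for large $L$ that
\begin{equation}\label{eq:goal}
D_K(P)\le\LL^CI .
\end{equation}
From now on all states are supported in $P\cap\Omega$, and integrals
without a variable extend over this set. For $0<h\le1$ define
\[
m_h=h^{-3}+h^{-1}\big(\Theta/(d+h)\big)^{2/\alpha}.
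\]
Since $2/\alpha\le5/2$, we have $m_{th}\le t^{-7/2}m_h$ for $t\le1$, and
$m_h\le h^{-7/2}\omega$.

\begin{lemma}\label{lem:excl}
If $0\le U\le U_0$ and $0<h\le1$, then
\[
\Big\langle\sum_{\rm electrons}U(x_i)\Big\rangle
\le CU_0h^2\av T+C\int Um_h .
\]
\end{lemma}

\begin{proof}
Cut space into horizontal slabs of height $h$. In each slab take the
maximal boxes of height $h$ contained in $\Omega$ whose base is a dyadic
square of side $2^{-k}h$, $k\ge0$. These boxes are disjoint. For
$x\in\Omega$, the point $x-(0,0,2h)$ lies in a box $\Pi(x)$ of width at
least $c\min\{h,((d(x)+h)/\Theta)^{1/\alpha}\}$. So
$|\Pi(x)|^{-1}\le Cm_h(x)$. Let $\tilde\phi(x)$ be the mean of $\phi$
over $\Pi(x)$. Integration along vertical lines and the Poincar\'e
inequality in each box give
$\|\phi-\tilde\phi\|_{L^2(\Omega)}\le Ch\|\nabla\phi\|_{L^2(\Omega)}$.
For orthonormal $\phi_k$, Bessel's inequality gives
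$\sum_k|\tilde\phi_k|^2\le Cm_h$. Apply
$|\phi|^2\le2|\phi-\tilde\phi|^2+2|\tilde\phi|^2$ to the eigenfunctions
of the one electron density matrix, whose eigenvalues are at most $1$.
\end{proof}

This splitting is in the spirit of \cite{Ru}. With $U=1$ it shows that
the Laplacian restricted to $P$ has at most $Ch^{-7/2}I$ eigenvalues
below $ch^{-2}$. As in Subsection \ref{sub:stab}, the entropy inequality
in \eqref{eq:D} follows with the constant $CI$. For the energy we need
two more lemmas.

\begin{lemma}\label{lem:count}
Let $0<s,\eta\le1$, let $n_s(x)$ be the number of electrons in the closed
ball of radius $s$ around $x$, and let
$X_s=\sum_{\rm electrons}\min\{n_s(x_i),1/s\}$. Then
$\av{X_s}\le C\eta\av T+(\LL/\eta)^C(I+\av N)$.
\end{lemma}

\begin{proof}
Color each electron red or blue by a fair coin, and let $n_s'$ count the
blue ones. Then $X_s\le N+4\,\E\sum_{\rm red}\min\{n_s'(x_i),1/s\}$. We
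freeze all other particles and apply Lemma \ref{lem:excl} to the red
electrons, with $h=\sqrt{\eta s}$. This gives
\[
\av{X_s}\le\av N+C\eta\av T
+C\eta^{-2}\Big\langle\int\min\{n_s,1/s\}\,m_{\sqrt s}\Big\rangle .
\]
We claim that for $n\ge0$ and $h\le1$
\[
\min\{n,h^{-2}\}\,m_h\le C(nh^{-6}\omega^{2/7}+\omega^{10/7}).
\]
The part $h^{-3}$ of $m_h$ is harmless. If $h\le h_*$, the other part is
at most $h^{-1}(h_*/h)^5\omega\le Ch^{-6}\omega^{2/7}$. If $h>h_*$, it is
at most $h^{-1}\omega$. Then either $\omega\le h^{-7}$ and
$h^{-1}\omega\le h^{-6}\omega^{2/7}$, or else
$h^{-3}\omega\le\omega^{10/7}$. This proves the claim.

The last integral is thus at most $CI+C\sum_{\rm electrons}U(x_i)$, where
$U=s^{-3}1_{B(0,s)}*(\omega^{2/7}1_{P\cap\Omega})$. We have
$U\le Ch_*^{-2}$ and $\int U^5\le CI$. There are $O(\LL)$ nonempty level
sets $\{4^k<U\le4^{k+1}\}$ with $k\ge0$. On each of them
\[
Um_{2^{-k}}\le C(U^{5/2}+U^{3/2}\omega)\le C(U^5+\omega^{10/7}).
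\]
Applying Lemma \ref{lem:excl} to each with $h=2^{-k}\sqrt{\eta'}$, we
obtain
$\av{\sum U(x_i)}\le\av N+C\LL\eta'\av T+C\eta'^{-2}I$. Choose
$\eta'=\eta^3/\LL$.
\end{proof}

The next lemma does not use the Pauli principle, and it uses only
vertical derivatives. Let $\cS$ be a vertical string of touching balls of
radius $r$, of total height $s$. Let $\cS'$ be its translate by $(0,0,s)$
and $\cC$ the cylinder circumscribed about $\cS\cup\cS'$. Write $n$ for
the number of particles in $\cC$, and $n'$ for the number of those among
them which have depth less than $2s$.

\begin{lemma}\label{lem:haar}
For $b=1_\cS-1_{\cS'}$ and $0<\eta\le1$,
\[
s^{-1}\av{v(b)}\ge-C\big\langle\eta\,T[1_\cC]
+\eta^{-1}\min\{n^2,n/s\}+n'/s\big\rangle .
\]
\end{lemma}

\begin{proof}
Condition on which particles are in $\cC$, on their horizontal
coordinates, and on the positions of the others. Then $n$ is fixed. If
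$n>\eta/s$, use $v(b)\ge-Cn$. So let $0<t:=ns/\eta\le1$.

Call a particle in $\cC$ good if the vertical segment of $\cC$ through it
lies in $\Omega$, and bad otherwise. At most $n'$ particles are bad. Let
$q=\nu(b)$, and let $q'$ be the contribution of the bad particles to $q$.
Then
\[
v(b)\ge\sum_{i\ \rm good}q_ib(x_i)\big(q+q'-q_ib(x_i)\big)+q'^2-Cn'.
\]
The bracket does not depend on the height of particle $i$. Along its
segment, $b$ is the derivative of a function which is bounded by $s$ and
vanishes at both ends. Integrating by parts and using the Schwarz
inequality, we bound the modulus of the expectation of the sum by
\[
Cs\,\av{T[1_\cC]}^{1/2}\big(n\av{q^2+q'^2+1}\big)^{1/2}
\le t\av{q^2+q'^2+1}+C\eta s\av{T[1_\cC]} .
\]
As $q^2\le v(b)+Cn$, it follows that
$(1+t)\av{v(b)}\ge-C\av{tn+\eta sT[1_\cC]+n'}$. This is the claim, because
$tn/s=n^2/\eta$ and $n^2\le n/s$.
\end{proof}

We now estimate \eqref{eq:balls} in three ranges. Let $r_0=h_*^{100}$.

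\emph{The range $r\le r_0$.} Use \eqref{eq:Vr} and, for fixed nuclei,
Lemma \ref{lem:excl} with $U_0=1/r$ and $h=r^{11/20}$. This gives
\[
\av{V_r}\ge-Cr^{1/10}\av T-Cr^{3/40}h_*^{-7}\av N .
\]
So this range contributes at least $-Ch_*^{1/2}\av{T+N}$.

\emph{The range $r_0\le r\le1$.} Let $\cS_k$ be a string of $2^k$ balls
of radius $r$, of height $s_k=2^{k+1}r$, and let
$V_{r,k}=4(rs_k)^{-2}\bar v(1_{\cS_k})$. Then $V_{r,0}=V_r$ and
$V_{r,k}\ge-CN/s_k$. By the parallelogram law,
\[
V_{r,k}=V_{r,k+1}+(rs_k)^{-2}\,\bar v(1_{\cS_k}-1_{\cS_k'}).
\]
Let $s=s_k\le1$ and $\eta=\LL^{-3}$. We integrate Lemma \ref{lem:haar}
over translations, noting that $\cS_k$ and $\cC$ have volume comparable
to $r^2s$.

The function $F(n)=\min\{n^2,n/s\}$ is increasing and satisfies
$F(a+b)\le4F(a)+4F(b)$. The cylinder is covered by a bounded number of
translates of $\cS_k$. If such a translate $\cS$ contains $n_e$ electrons,
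it contains at most $C(n_e+|\nu(1_\cS)|)$ particles. Since $\cS$ has
diameter $s$,
\begin{align*}
\frac1{r^2s}\int F(N[1_{\cC+y}])\,dy
&\le CX_s+\frac C{r^2s}\int\nu(1_{\cS_k+y})^2\,dy\\
&\le CX_s+C'sV_{r,k}+CN
\end{align*}
with a constant $C'>0$. The terms with $n'$ give $Cs^{-1}N[1_{d<2s}]$.
This is at most $C(\eta T+\eta^{-1}N)$, because
$\sup|\phi|^2\le2\|\phi\|_2\|\phi'\|_2$ on each vertical half line. Using
Lemma \ref{lem:count} with $\eta^2$ in place of $\eta$, we arrive at
\[
(1+C\eta^{-1}s_k)\av{V_{r,k}}\ge\av{V_{r,k+1}}
-C\eta\av T-\LL^C(I+\av N).
\]
Hence the negative part of $\av{V_{r,k}}$ exceeds that of
$\av{V_{r,k+1}}$ by at most $C\eta\av T+\LL^C(I+\av N)$. After $O(\LL)$
steps we reach $s_k>1$, where $V_{r,k}\ge-CN$. As
$\int_{r_0}^1dr/r=O(\LL)$, this range contributes at least
$-C\LL^{-1}\av T-\LL^C(I+\av N)$.

\emph{The range $r\ge1$.} Here $V_r\ge-CN$. For $1\le r\le2$ the Schwarz
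inequality in $y$ gives $V_r\ge c(N_e-zN_n)^2-CN$, since $P$ has a fixed
size.

Altogether,
\[
\av{V_Y-KN}\ge c\av{(N_e-zN_n)^2}-C\LL^{-1}\av T-\LL^{C_1}(I+\av N)
\]
for some constant $C_1$. Now $N\le CN_e+C|N_e-zN_n|$. The second term is
absorbed by the square at the price $C\LL^{2C_1}$. For the first, Lemma
\ref{lem:excl} gives $\av{N_e}\le Ch^2\av T+Ch^{-7/2}I$, and we take
$h^2=\LL^{-C_1-1}$. For large $L$ this proves \eqref{eq:goal}. \qed

\subsection{Proof of Theorem \ref{thm:holder}\,(b)}

Fix a smooth $\Z^2$-periodic function $0\le\psi\le1$ which vanishes near
the edges of the unit square and equals $1$ on $[1/4,3/4]^2$.

\begin{lemma}\label{lem:comb}
There are $\varepsilon,h_0>0$ with the following property. Let
$h\le h_0$, $w=\varepsilon h^{7/2}$, and let $n\ge1/w$ be an integer.
Suppose that in $[0,nw]^2\times(-1,\infty)$ the set $\Lambda$ is given by
\[
x_3<\varphi_0(x')+h\psi(x'/w)+\varphi_1(x'),
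\]
where $\varphi_0\ge0$ has Lipschitz constant at most $h^{-1/2}$, and
$\varphi_1$ is continuous with $0\le\varphi_1\le h/10$. Then, with $C$
independent of $h$ and $\Lambda$,
\[
G^{\rm N}(\Lambda)\le g|\Lambda|+C\Sigma(\Lambda)-n^2h^{-2}.
\]
\end{lemma}

\begin{proof}
We construct a vector in Fock space with vanishing mean charge density
and with $\av{T+V-\bmu\cdot\bN}\le-n^2h^{-2}$, whose particles lie within
distance $2h$ of $\partial\Lambda$. It has zero mean interaction with any
independent state in $Z^+$, so the lemma follows from \eqref{eq:upper}.
The constants below do not depend on $\varepsilon$, provided that $h_0$
is small depending on $\varepsilon$.

Divide $[0,nw]^2$ into $n^2$ squares of side $w$, and let $a_j$ be the
value of $\varphi_0$ at the center of the $j$-th one. Take
$\zeta\in C_0^\infty(1/4,3/4)$ with $0\le\zeta\le1$ and $\zeta=1$ on
$[1/3,2/3]$. Let $\phi_j\ge0$ be the normalized function on $\Lambda$
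which is proportional to $\zeta((x_3-a_j)/h)$ over the $j$-th square and
vanishes elsewhere. At these heights $\Lambda$ does not meet the sides of
the column over the square, and it contains its central part. Hence
$\phi_j\in H^1(\Lambda)$, $\|\nabla\phi_j\|_2^2\le Ch^{-2}$, and
\[
\varrho:=\sum_j\phi_j^2\le C\ell^{-4},\qquad
\ell:=(hw^2)^{1/4}=\varepsilon^{1/2}h^2 .
\]
Note that $w\ll\ell\ll h$, and that $\varphi_0$ varies by $o(h)$ over
distances of order $\ell$.

We put one electron into each $\phi_j$. Let $\E$ refer to their
independent positions $x_j$. Let $0\le\chi\le1$ be a smooth function
supported in $B(0,\ell)$, equal to $1$ on $B(0,\ell/2)$, with
$|\nabla\chi|\le C/\ell$. For $0<t\le1$ set
\[
X_j(y)=\chi(y-x_j)-\E\chi(y-x_j),\qquad X=t\ell\sum_jX_j,\qquad
b=(1-\E X^2)^{1/2}.
\]
Since $\sum_j\E X_j^2\le C/\ell$ and $|X_j|\le1$, independence gives
\[
\E X^2\le C\ell,\qquad\E X^4\le C\ell^2,\qquad
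\E|\nabla X|^2\le Ct^2/\ell .
\]
In particular $1/2\le b\le1$ and $|\nabla b|\le C$. Given the $x_j$, we
put the nuclei into the coherent state of the real function
$f=z^{-1/2}\sqrt\varrho\,(b+X)$. Antisymmetrizing in the electrons changes
no expectation below, because the $\phi_j$ have disjoint supports. As
$z\E f^2=\varrho$, the mean charge density vanishes and $\av N\le Cn^2$.
The kinetic energy is
\[
\sum_j\big(\|\nabla\phi_j\|_2^2+\E\|\nabla_{x_j}f\|_2^2\big)
+M^{-1}\E\|\nabla f\|_2^2\le Cn^2(h^{-2}+t^2/\ell).
\]

Write $zf^2=\varrho+\sigma_1+\sigma_2$ with $\sigma_1=2\varrho bX$ and
$\sigma_2=\varrho(X^2-\E X^2)$, and let
$\mathcal D(\sigma)=\iint\sigma(x)\sigma(y)|x-y|^{-1}$. The mean
repulsion of the electrons is at most $\frac12\mathcal D(\varrho)$, and
$\E\sigma_1=\E\sigma_2=0$. Therefore
\[
\av V\le\E\mathcal D(\sigma_1)+\E\mathcal D(\sigma_2)
-\sum_j\E\int\frac{\sigma_1(y)+\sigma_2(y)}{|x_j-y|}\,dy .
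\]
By independence,
$\E\mathcal D(\sigma_1)\le Cn^2(t\ell)^2\ell^{-8}\ell^5=Cn^2t^2/\ell$.
The values of $\sigma_2$ at points more than $3\ell$ apart horizontally
are independent, and $\E\sigma_2^2\le C\ell^2\varrho^2$. Hence
$\E\mathcal D(\sigma_2)\le Cn^2\log(1/h)$. The $j$-th term of the last
sum equals
\[
\int\varrho(y)\operatorname{Cov}\Big(|x_j-y|^{-1},\;
2t\ell\,b(y)\chi(y-x_j)+t^2\ell^2X_j(y)^2\Big)\,dy .
\]
With probability at least $c$, the height of $x_j$ is within $h/10$ of
$a_j+h/2$. Then $\varrho\ge c\ell^{-4}$ on a fixed fraction of
$B(x_j,\ell/2)$. So the expectation of the product contributes at least
$ct/\ell$. The product of the expectations contributes at most
$Ch^{-1}\log(1/h)$, because $\E|x_j-y|^{-1}\le Ch^{-1}\log(1/h)$ for all
$y$. In total,
\[
\av{T+V-\bmu\cdot\bN}\le
n^2h^{-2}\big(C+\varepsilon^{-1/2}(Ct^2-ct)\big).
\]
Choose first $t$ and then $\varepsilon$ small.
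\end{proof}

Let $n_k=2^{k!}$. Put $\varphi(x')=\sum_kn_k^{-\alpha}\psi(n_kx')$ on
$[0,1]^2$, and $\varphi=0$ elsewhere. This function is $\alpha$-H\"older,
since $\sum_kn_k^{-\alpha}\min\{1,n_kr\}\le Cr^\alpha$. So
\[
\Lambda=\{x:\ x'\in(-1,2)^2,\ -1<x_3<\varphi(x')\}
\]
is connected and of class $C^{0,\alpha}$. Take
$L=\varepsilon^{-2/5}n_k^{(7\alpha-2)/5}$. In $\Lambda_L$ the $k$-th term
of the series has period $w=L/n_k$ and height
$h=Ln_k^{-\alpha}=\varepsilon^{-2/5}n_k^{-2(1-\alpha)/5}$, and
$w=\varepsilon h^{7/2}$. For large $k$ the sum of the earlier terms has
Lipschitz constant at most $Cn_{k-1}\le h^{-1/2}$, and the sum of the
later terms is at most $h/10$. Thus Lemma \ref{lem:comb} applies with
$n=n_k$. Since $n_k^2h^{-2}=cL^\gamma$ and
$\Sigma(\Lambda_L)=O(L^{3-\alpha})=o(L^\gamma)$, the claim follows. \qed

\subsection{Proof of Theorem \ref{thm:elastic}}

The upper bound follows from $G^\sigma\le G^{\rm D}$. For a Lipschitz
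domain the trace inequality
\[
\int_{\partial\Lambda_L}|\phi|^2\le
\int_{\{x\in\Lambda_L:\,\dist(x,\partial\Lambda_L)<1\}}
\big(\eta|\nabla\phi|^2+C_\eta|\phi|^2\big)
\]
holds for every $\eta>0$, uniformly in $L\ge1$. On this layer $W\ge c$.
So the boundary term in the Hamiltonian is at least
$-\frac14(T[W]+KN[W])$ if $K$ is large, depending on $\sigma$ and
$\Lambda$. Lemmas \ref{lem:lower} and \ref{lem:stab} and the bound
\eqref{eq:W} now give
$G^\sigma(\Lambda_L)\ge g|\Lambda_L|-CL^2$. \qed

\end{document}
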